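\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsfonts, amsthm, enumerate}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}
\def\1{\mathbf{1}}

\begin{document}

\title[The chromatic number of random graphs]
{Geometric influences and two-point concentration of the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the chromatic number of the random graph $G(n,p)$ is concentrated on two consecutive values whenever $p\le n^{-1/3-\eps}$. This passes the barrier $p\le n^{-1/2-\eps}$ reached by Alon and Krivelevich in 1997. For $n^{-1/3+\eps}\le p\le 1-\eps$ we show that the fluctuations are at most of order $\sqrt n\,(p/\log n)^{3/2}$. This improves the bound $\sqrt n\,p/\log n$ of Alon, Scott, and Surya and Warnke, and it is new even for $p=1/2$. Both results come from a variance inequality for graph parameters, which we prove by random restrictions and $L^1$-influence estimates for partial Fourier coefficients.
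\end{abstract}

\maketitle

\section{Introduction}
The binomial random graph $G(n,p)$ has vertex set $[n]=\{1,\dots,n\}$, and each pair of vertices is an edge independently with probability $p=p(n)$. Its chromatic number $\chi(G(n,p))$ is one of the most studied random variables in combinatorics. The first order asymptotics were found by Bollob\'as \cite{Bol} and {\L}uczak \cite{L1}. The size of the fluctuations is much less well understood.

We first recall what is known. Below, \emph{whp} means with probability tending to $1$ as $n\to\infty$, and $\omega=\omega(n)$ is any function tending to infinity. Shamir and Spencer \cite{SS} used the vertex exposure martingale to show that $\chi(G(n,p))$ lies whp in an interval of length $\omega\sqrt n$, and that an interval of bounded length suffices if $p\le n^{-1/2-\eps}$. {\L}uczak \cite{L2} proved that two consecutive values suffice if $p\le n^{-5/6-\eps}$. Alon and Krivelevich \cite{AK} extended this \emph{two-point concentration} to the range
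\begin{equation}\label{eq:AK}
p\le n^{-1/2-\eps},\qquad \eps>0\text{ fixed}.
\end{equation}
For constant $p$, Alon (see \cite{AS}) and Scott \cite{Sc} shortened the interval of Shamir and Spencer by a factor $\log n$. Surya and Warnke \cite{SW} carried this over to all $n^{-1/2+\eps}\le p\le 1-\eps$, obtaining an interval of length
\begin{equation}\label{eq:SW}
\omega\sqrt n\,\frac{p}{\log n}.
\end{equation}
In the other direction, Heckel \cite{H} showed that two-point concentration fails for $p=1/2$. Heckel and Riordan \cite{HR}, with an estimate of Heckel and Panagiotou \cite{HP}, showed that in this case a length of order $\sqrt n\log\log n/\log^3n$ is needed for infinitely many $n$.

This leaves the question, open since \cite{AK}, of whether two-point concentration survives at $p=n^{-1/2}$ and beyond. To our knowledge, even an interval of bounded length was not known for any $p=n^{-\gamma}$ with $\gamma\le 1/2$. Our first result answers the question affirmatively.

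\begin{thm}\label{thm:main1}
Let $\eps>0$ and $p\le n^{-1/3-\eps}$. Then there is an integer $k=k(n,p)$ such that whp
$$\chi(G(n,p))\in\{k,k+1\}.$$
\end{thm}

For comparison, when $p$ is close to $n^{-1/3}$ the length in \eqref{eq:SW} is close to $n^{1/6}$. Our second result improves \eqref{eq:SW} by a factor $\sqrt{p/\log n}$ for larger $p$.

\begin{thm}\label{thm:main2}
Let $\eps>0$, $n^{-1/3+\eps}\le p\le 1-\eps$ and $\omega\to\infty$. Then $\chi(G(n,p))$ lies whp in a deterministic interval of length at most
$$\omega\sqrt n\,\Big(\frac{p}{\log n}\Big)^{3/2}.$$
In particular, length $\omega\sqrt n/\log^{3/2}n$ suffices for $G(n,1/2)$.
\end{thm}

The bounds \eqref{eq:AK} and \eqref{eq:SW} have a common source. One considers the least number of vertices whose deletion leaves a $k$-colorable graph. This number is vertex-Lipschitz, so its variance is $O(n)$, and a set of about $\sqrt n$ vertices remains to be colored. We show that the variance is in fact much smaller. The reason is captured by the following definition, in which a graph on $[n]$ is identified with its edge set.

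\begin{defi}\label{def:cert}
Let $a\ge1$ be an integer. A real function $f$ of graphs on $[n]$ is \emph{$a$-certifiable} if the following hold.
\begin{itemize}
\item[(i)] $f$ is invariant under permutations of $[n]$.
\item[(ii)] $|f(G)-f(G')|\le 1$ whenever $G$ and $G'$ differ only in edges at a single vertex.
\item[(iii)] Every $G$ has a \emph{certificate}: a graph $M$ on $[n]$ of maximum degree at most $a$ such that $f(G\cup F)=f(G)$ for every edge set $F$ disjoint from $M$.
\end{itemize}
\end{defi}

In the application, $M$ consists of the monochromatic pairs of an optimal partial coloring, and $a$ is of order $(\log n)/p$. Our third result is the variance inequality behind the first two.

\begin{thm}\label{thm:main3}
Let $\eps>0$, $K\ge 1$ and $p_0<1$. There is a constant $C=C(\eps,K,p_0)$ with the following property. If $n\ge2$, $0<p\le p_0$ and $f$ is $a$-certifiable with $pa\le K\log n$, then
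$$\Var[f(G(n,p))]\le C\Big(\frac{np}{\log n}+\frac{n^{\eps}}{p}\Big).$$
\end{thm}

The proof takes its main idea from the work of Blecher, Gao and Xu \cite{BGX} on geometric (that is, $L^1$) influences, which builds on the random restriction method of Kelman, Khot, Kindler, Minzer and Safra \cite{KKKMS}. One fixes a dyadic range of the Fourier spectrum and picks a random set of sites of matching density. The characters meeting this set in exactly one site are collected into partial Fourier coefficients, and these are bounded through $L^1$-influences. Here the sites are the vertices. A site therefore carries a whole star of edges, and we need $L^1$-influences of higher order, which also appear in \cite{BGX}. The outcome is that $f$ has little weight on small sparse graphs. It has almost no weight on small dense graphs, because $G(n,p)$ rarely contains them. What remains is supported on graphs with at least $c(\log n)/p$ vertices, and the usual bound $O(n)$ counts each of these once for every vertex.

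Several other ingredients have earlier sources. The use of symmetry to locate the spectrum of a graph property goes back to Bourgain and Kalai \cite{BK}, and Friedgut \cite{F} discards the characters of rare subgraphs in a related way. We also recall restrictions to the edges meeting a block of vertices from recent work on threshold widths of graph properties, and we claim no novelty for that device. Lemma \ref{lem:count} is a crude relative of Mansour's $L^1$ bound for DNF formulas \cite{M}. Lemma \ref{lem:hyper} is a form of the global hypercontractivity of Keevash, Lifshitz, Long and Minzer \cite{KLLM}. The passage from Theorem \ref{thm:main3} to the chromatic number follows \cite{L2,AK,Sc,SW}; we give it in full, since our parameters are different.

Section 2 collects the Fourier analytic tools. Theorem \ref{thm:main3} is proved in Section 3. We deduce Theorem \ref{thm:main1} in Section 4 and Theorem \ref{thm:main2} in Section 5. Section 6 describes what remains open.

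\section{Preliminaries on Fourier Analysis of Graph Parameters}
We refer to \cite{O} for background on Fourier analysis and to \cite{AS} for the standard probabilistic tools. Logarithms are natural. Throughout, $q=1-p$, and expectations and norms are taken with respect to the $p$-biased product measure.

\subsection{Fourier expansion}
For a pair $e$ of vertices, let $x_e\in\{0,1\}$ indicate whether $e\in G$. The functions
$$\phi_S=\prod_{e\in S}\frac{x_e-p}{\sqrt{pq}},$$
indexed by the edge sets $S$ on $[n]$, form an orthonormal basis. We write $f=\sum_S\widehat f(S)\phi_S$, so that $\Var[f]=\sum_{S\neq\emptyset}\widehat f(S)^2$. We denote by $|S|$ the number of edges of $S$, by $V(S)$ the set of vertices they cover, and by $\deg_S(v)$ the degree of $v$ in $S$. For a vertex $v$ and a set $U\subseteq[n]\setminus\{v\}$, the star $\{vu:u\in U\}$ is denoted by $vU$.

\subsection{Derivatives and $L^1$-influences}
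For an edge set $H$, put
$$\partial_Hf(G)=\sum_{F\subseteq H}(-1)^{|H\setminus F|}f\big((G\setminus H)\cup F\big).$$
This function does not depend on the coordinates in $H$, and
\begin{equation}\label{eq:der}
\partial_Hf=(pq)^{-|H|/2}\sum_{S\supseteq H}\widehat f(S)\,\phi_{S\setminus H}.
\end{equation}
Up to normalization, $\|\partial_Hf\|_1$ is the $L^1$-influence of $H$ on $f$. We use the same notation on any $p$-biased cube.

\begin{lem}\label{lem:basic}
Suppose that $f$ satisfies Definition \ref{def:cert} (ii). Then
\begin{itemize}
\item[(i)] $\sum_S|V(S)|\,\widehat f(S)^2\le n/4$;
\item[(ii)] for $H\ne\emptyset$, we have $|\partial_Hf|\le 2^{|H|-1}$ and $\sum_{S\supseteq H}\widehat f(S)^2\le(4p)^{|H|}$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The sum of $\widehat f(S)^2$ over all $S$ with $v\in V(S)$ is the expected conditional variance of $f$ given the edges not at $v$. Under this conditioning $f$ takes values in an interval of length $1$, so the conditional variance is at most $1/4$. Now sum over $v$.

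(ii) The function $\partial_Hf$ is a signed sum of $2^{|H|-1}$ differences along a single edge, each of modulus at most $1$. The second assertion follows from this and \eqref{eq:der}.
\end{proof}

\subsection{Hypercontractivity}
Let $h^{\le r}$ denote the part of $h$ of Fourier degree at most $r$. We include the short proof of the next lemma, by the replacement argument of \cite{KLLM}. It uses Bonami's lemma \cite{O}: a multilinear polynomial $P$ of degree at most $r$ in independent uniform signs satisfies $\E P^4\le 9^r(\E P^2)^2$.

\begin{lem}\label{lem:hyper}
Let $h$ be a function on a $p$-biased cube with $|h|\le 1$, and let $r\ge1$. Assume that $\|\partial_Th\|_2^2\le\beta$ for every set $T$ of coordinates with $0\le|T|\le r$. Then
$$\|h^{\le r}\|_2^2\le (864^r\beta)^{1/3}\,\|h\|_1 .$$
\end{lem}
\begin{proof}
Put $\lambda=pq$ and $P=h^{\le r}$. A single normalized coordinate $\phi$ satisfies $\E\phi=0$, $\E\phi^2=1$, $|\E\phi^3|\le\lambda^{-1/2}$ and $\E\phi^4\le\lambda^{-1}$. Hence, for real numbers $A,B$ and a uniform sign $\xi$,
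$$\E(A+\phi B)^4\le A^4+8A^2B^2+3\lambda^{-1}B^4\le \E(A+2\xi B)^4+3\lambda\,(\lambda^{-1/2}B)^4 .$$
Here $\lambda^{-1/2}B$ is the derivative of $A+\phi B$. Applying this to one coordinate after another, we get
$$\E P^4\le\sum_{|T|\le r}(3\lambda)^{|T|}\,\E P_T^4,$$
where $P_T$ is obtained from the Fourier expansion of $\partial_TP$ by replacing the normalized coordinates by independent copies of $2\xi$. By Bonami's lemma, $\E P_T^4\le 144^r\|\partial_TP\|_2^4$. By \eqref{eq:der}, we have $\|\partial_TP\|_2^2\le\|\partial_Th\|_2^2\le\beta$ and $\sum_T\lambda^{|T|}\|\partial_TP\|_2^2\le 2^r\|P\|_2^2$. Therefore $\E P^4\le 864^r\beta\|P\|_2^2$. Finally, H\"older's inequality and $|h|\le1$ give
$$\|P\|_2^8=(\E[hP])^4\le\|h\|_{4/3}^4\,\E P^4\le\|h\|_1^3\cdot864^r\beta\,\|P\|_2^2,$$
which is the assertion.
\end{proof}

\subsection{Partial Fourier series and random subsets}\label{sec:partial}
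Let $v\in W\subseteq[n]$ and $W^c=[n]\setminus W$. Let $z=G[W^c]$ be the graph induced on $W^c$, and let $y=(x_{vu})_{u\in W^c}$ record the edges from $v$ to $W^c$. Define
$$g_z(y)=\E[f\mid z,y].$$
For each $z$, this is a function on the $p$-biased cube $\{0,1\}^{W^c}$. Its Fourier coefficients are the partial Fourier coefficients
\begin{equation}\label{eq:partial}
\widehat{g_z}(U)=(pq)^{|U|/2}\,\E[\partial_{vU}f\mid z]=\sum_{V(S')\subseteq W^c}\widehat f(S'\cup vU)\,\phi_{S'}(z),\qquad U\subseteq W^c .
\end{equation}
For $r\ge1$ we set
$$\Lambda_r(v,W)=\E_z\sum_{1\le|U|\le r}\widehat{g_z}(U)^2 .$$

\begin{lem}\label{lem:random}
Let $s\ge2$ be real, $v\in[n]$ and $w=\lceil n/(2s)\rceil$. If $W$ is a uniformly random subset of $[n]$ of size $w$ containing $v$, then
$$\sum_{\substack{|V(S)|\le s\\ 1\le\deg_S(v)\le r}}\widehat f(S)^2\le 2\,\E_W\big[\Lambda_r(v,W)\big].$$
\end{lem}
\begin{proof}
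By \eqref{eq:partial} and Parseval's identity, $\Lambda_r(v,W)$ is the sum of $\widehat f(S)^2$ over all $S$ with $V(S)\cap W=\{v\}$ and $\deg_S(v)\le r$. Let $S$ occur on the left-hand side of the assertion, and put $m=|V(S)|$. Since $w-1\le n/(2m)$ and $m\le n$,
$$\Pr\big[V(S)\cap W\neq\{v\}\big]\le\frac{(m-1)(w-1)}{n-1}\le\frac{(m-1)n}{2m(n-1)}\le\frac12 .$$
Taking the expectation over $W$ gives the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main3}}
In this section $f$ is $a$-certifiable.

\subsection{A key lemma}
The following lemma says that, once the edges at the other vertices of $W$ are averaged out, the star of $v$ has little effect on $f$ in low degrees.

\begin{lem}\label{lem:key}
Let $v\in W\subseteq[n]$, $r\geq 1$ and $\tau=a/|W|$. Then
\begin{itemize}
\item[(i)] $\Lambda_r(v,W)\le r\,2^{r^2}(8/q)^r\,(1+pa)^r\,\tau$;
\item[(ii)] $\Lambda_r(v,W)\le (40/q)^r\,pa\,\tau^{1/3}$.
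\end{itemize}
\end{lem}

We will use (i) for bounded $r$ and (ii) for $r$ of order $\log n$. Both rest on two estimates for the conditional $L^1$-influences of stars. The first shows that each of them is small.

\begin{lem}\label{lem:small}
For every $z$ and every $U\subseteq W^c$ with $|U|=j\ge1$,
$$\E\big[\,|\partial_{vU}f|\;\big|\;z\big]\le(4/q)^j\,\tau .$$
\end{lem}
\begin{proof}
Given $G$, choose $M$ uniformly at random among all certificates of $G$. Since $f$ is invariant, the conditional law of $(G,M)$ given $z$ is invariant under the permutations of $W$. Fix $u\in W^c$. The probability $\Pr[v'u\in M\mid z]$ is then the same for all $v'\in W$. As $u$ has degree at most $a$ in $M$, it follows that
\begin{equation}\label{eq:sym}
\Pr[vu\in M\mid z]\le\tau .
\end{equation}

The function $\partial_{vU}f$ does not depend on the edges in $vU$, and these edges are independent of all the others. Hence
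\begin{equation}\label{eq:absent}
q^j\,\E\big[\,|\partial_{vU}f|\;\big|\;z\big]=\E\big[\,|\partial_{vU}f|\,\1_{\{vU\cap G=\emptyset\}}\;\big|\;z\big].
\end{equation}
If $vU$ is disjoint from both $G$ and $M$, then $f(G\cup F)=f(G)$ for all $F\subseteq vU$, so $\partial_{vU}f(G)=0$. By Lemma \ref{lem:basic} (ii) and \eqref{eq:sym}, the right-hand side of \eqref{eq:absent} is therefore at most $2^{j-1}j\tau\le4^j\tau$.
\end{proof}

The second estimate bounds the total $L^1$-influence of the stars of a given size.

\begin{lem}\label{lem:count}
For every $z$ and every $j\ge1$,
$$\sum_{U\subseteq W^c,\ |U|=j}(pq)^j\,\E\big[\,|\partial_{vU}f|\;\big|\;z\big]\le 2^{j-1}\,2^{\binom j2}\,(pa)^j .$$
\end{lem}
\begin{proof}
Fix one certificate $M(G')$ for every graph $G'$. By \eqref{eq:absent} and Lemma \ref{lem:basic} (ii), it suffices to show the following for each $G$: at most $2^{\binom j2}a^j$ sets $U$ of size $j$ satisfy $vU\cap G=\emptyset$ and $\partial_{vU}f(G)\ne0$.

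We claim that such a set $U$ can be ordered as $u_1,\dots,u_j$ so that, for each $i$,
\begin{equation}\label{eq:chain}
vu_i\in M(G\cup vF)\quad\text{for some }F\subseteq\{u_1,\dots,u_{i-1}\}.
\end{equation}
Take a longest sequence of distinct elements of $U$ with this property, and let $U'$ be its set of terms (possibly empty). By maximality, $v(U\setminus U')$ is disjoint from $M(G\cup vF')$ for every $F'\subseteq U'$. Thus
$$f(G\cup vF)=f\big(G\cup v(F\cap U')\big)\qquad\text{for all }F\subseteq U .$$
If $U'\neq U$, this forces $\partial_{vU}f(G)=0$, which is excluded. So $U'=U$, as claimed.

Given $u_1,\dots,u_{i-1}$, condition \eqref{eq:chain} leaves at most $2^{i-1}a$ choices for $u_i$. The product of these numbers over $1\le i\le j$ is $2^{\binom j2}a^j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We prove both bounds for each fixed $z$, and write $g=g_z$.

(i) By \eqref{eq:partial}, $\widehat g(U)^2\le(pq)^{|U|}\,\E[\,|\partial_{vU}f|\mid z]^2$. We bound one of the two conditional expectations by Lemma \ref{lem:small} and sum the other by Lemma \ref{lem:count}. This gives
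$$\sum_{|U|=j}\widehat g(U)^2\le (8/q)^j\,2^{j^2}(pa)^j\,\tau .$$
Summing over $1\le j\le r$ proves (i).

(ii) For $u\in W^c$ let $h_u=\partial_ug$, regarded as a function of the remaining coordinates. For $T\subseteq W^c\setminus\{u\}$ we have
$$\partial_Th_u=\E[\partial_{v(T\cup\{u\})}f\mid z,y].$$
In particular $|\partial_Th_u|\le2^{|T|}$ and $|h_u|\le1$. If $|T|\le r$, then Lemma \ref{lem:small} gives
$$\|\partial_Th_u\|_2^2\le2^{|T|}\|\partial_Th_u\|_1\le(8/q)^{r+1}\tau\le(8/q)^{2r}\tau .$$
Since $864\cdot64\le40^3$, Lemma \ref{lem:hyper} yields $\|h_u^{\le r}\|_2^2\le(40/q)^r\tau^{1/3}\|h_u\|_1$. By \eqref{eq:der} and the case $j=1$ of Lemma \ref{lem:count},
\begin{align*}
\sum_{1\le|U|\le r}\widehat g(U)^2&\le\sum_{u\in W^c}pq\,\|h_u^{\le r}\|_2^2\\
&\le(40/q)^r\tau^{1/3}\sum_{u\in W^c}pq\,\|h_u\|_1\le(40/q)^r\,\tau^{1/3}\,pa. \qedhere
\end{align*}
\end{proof}

\subsection{Dense and sparse characters}
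Let $t\ge1$ be an integer. We call a nonempty edge set $S$ \emph{$t$-dense} if $|S|\ge t\,|V(S)|$, and \emph{$t$-sparse} otherwise.

\begin{lem}\label{lem:dense}
Let $s>0$ satisfy $n(6sp/t)^t\le1/2$. Then
$$\sum_{\substack{S\ t\text{-dense}\\ |V(S)|\le s}}\widehat f(S)^2\le1 .$$
\end{lem}
\begin{proof}
A $t$-dense $S$ with $|V(S)|=m$ contains a set $H$ of exactly $tm$ edges lying within $m$ vertices. The number of such sets $H$ on $[n]$ is at most
$$n^m\binom{\binom m2}{tm}\le n^m\Big(\frac{em}{2t}\Big)^{tm}.$$
By Lemma \ref{lem:basic} (ii), the sum in question is at most
\[
\sum_{2\le m\le s}\Big(n\Big(\frac{2emp}{t}\Big)^t\Big)^m\le\sum_{m\ge2}2^{-m}\le1. \qedhere
\]
\end{proof}

For real $s\ge2$, define the sparse weight at scale $s$ by
$$\mathcal W_t(s)=\sum_{\substack{S\ t\text{-sparse}\\ s/2<|V(S)|\le s}}\widehat f(S)^2 .$$

\begin{lem}\label{lem:sparse}
Let $s\ge2$ and $r=4t$. Then
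\begin{itemize}
\item[(i)] $\mathcal W_t(s)\le 16\,r\,2^{r^2}(8/q)^r(1+pa)^r\,a$;
\item[(ii)] $\displaystyle\mathcal W_t(s)\le\frac{8n}{s}\,(40/q)^r\,pa\,\Big(\frac{2as}{n}\Big)^{1/3}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $S$ be counted in $\mathcal W_t(s)$. Its average degree on $V(S)$ is less than $2t$. So at least $|V(S)|/2>s/4$ vertices $v$ satisfy $1\le\deg_S(v)\le r$. Summing Lemma \ref{lem:random} over $v\in[n]$, we get
$$\frac s4\,\mathcal W_t(s)\le 2n\max_{v,W}\Lambda_r(v,W),$$
where the maximum is over $v\in W$ with $|W|=\lceil n/(2s)\rceil$. For such $W$ we have $\tau\le2as/n$. Both bounds now follow from Lemma \ref{lem:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
In this proof, $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $\eps,K,p_0$. We may assume that $\eps\le1$. By Lemma \ref{lem:basic} (i), we may also assume that $n$ is large. Put $\eta=\eps/9$, and choose $0<c\le1$ such that $4c\log(40/(1-p_0))\le\eta$. Define
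$$t_1=\lceil2/\eta\rceil,\quad s_1=\frac{n^{-\eta}}{p},\qquad t_2=\lceil c\log n\rceil,\quad s_2=\frac{e^{-2/c}\,t_2}{6p}.$$
For large $n$ we have $s_1\le s_2\le(\log n)/p$, and both pairs $(t_1,s_1)$ and $(t_2,s_2)$ satisfy the hypothesis of Lemma \ref{lem:dense}. We split $\sum_{S\ne\emptyset}\widehat f(S)^2$ into three parts.

\medskip
\noindent\textbf{Part 1}: $|V(S)|\le s_1$.
The $t_1$-dense sets contribute at most $1$. The $t_1$-sparse sets are covered by $O(\log n)$ dyadic scales, since $|V(S)|\le n$. By Lemma \ref{lem:sparse} (i) and $pa\le K\log n$, this part is
$$\lesssim 1+\frac{(\log n)^{4t_1+2}}{p}\lesssim\frac{n^\eps}{p}.$$

\noindent\textbf{Part 2}: $s_1<|V(S)|\le s_2$.
The $t_2$-dense sets contribute at most $1$. The $t_2$-sparse sets are covered by the scales $s=2^{-i}s_2$, $i\ge 0$, with $s\ge\max\{s_1,2\}$. There are $O(\log n)$ of these. The choice of $c$ gives $(40/q)^{4t_2}\lesssim n^\eta$. By Lemma \ref{lem:sparse} (ii), the sparse sets contribute
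$$\lesssim\log n\cdot\frac n{s_1}\cdot n^\eta\log n\cdot\Big(\frac{as_2}{n}\Big)^{1/3}\lesssim n^{2\eta}(\log n)^3\,\frac{np}{(np^2)^{1/3}} .$$
If $np^2\ge n^{9\eta}$, this is $\lesssim np/\log n$. Otherwise
$$\frac{np}{(np^2)^{1/3}}=\frac{(np^2)^{2/3}}{p}\le\frac{n^{6\eta}}{p},$$
and the contribution is $\lesssim n^{9\eta}/p=n^\eps/p$.

\medskip
\noindent\textbf{Part 3}: $|V(S)|>s_2$.
By Lemma \ref{lem:basic} (i), this part is at most $n/(4s_2)\lesssim np/\log n$.

\medskip
Adding the three parts proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}
We first show that, with the right number of colors, only few vertices need to be left uncolored. The choice of $k$ below is the one used in \cite{L2,AK}.

\begin{lem}\label{lem:delete}
Let $\delta>0$ and $p_0<1$. There is $C=C(\delta,p_0)\ge 1$ such that the following holds for all large $n$, all $0<p\le p_0$ and all $1/\log n\le\theta<1$. Let $G=G(n,p)$, and let $k$ be the least integer with $\Pr[\chi(G)\le k]\ge\theta$. Then $k\ge np/(6\log n)$, and with probability at least $1-\theta$ there is a set $R\subseteq[n]$ with
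$$\chi(G-R)\le k\qquad\text{and}\qquad|R|\le\frac{C}{\sqrt\theta}\Big(\frac{np}{\log n}+\frac{n^\delta}{p}\Big)^{1/2}.$$
\end{lem}
\begin{proof}
Let $a=\lceil3(\log n)/p\rceil+1$, so that $pa\le6\log n$. The probability that $G$ has an independent set of size $a$ is at most
$$\big(ne^{-p(a-1)/2}\big)^a\le n^{-a/2}\le1/n\le\theta/2 .$$
Let $f(G)$ be the least size of a set $R$ such that the vertices outside $R$ can be partitioned into at most $k$ independent sets, each of size at most $a$. By the choice of $k$ and the last display, $\Pr[f=0]\ge\theta/2$. In particular $k\ge n/a\ge np/(6\log n)$.

The function $f$ is $a$-certifiable. It is clearly invariant. If $G$ and $G'$ differ only at $v$ and $R$ works for $G$, then $R\cup\{v\}$ works for $G'$, which gives Definition \ref{def:cert} (ii). For (iii), take an optimal $R$ and a corresponding partition, and let $M$ consist of the pairs lying in a common class. Then $M$ has maximum degree less than $a$. If $F$ is disjoint from $M$, the same partition works for $G\cup F$, so $f(G\cup F)\le f(G)$. The reverse inequality holds because adding edges cannot decrease $f$.

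Let $\sigma^2=\Var[f]$. Since $\Pr[f=0]\ge\theta/2$, Chebyshev's inequality gives $\E f\le\sigma\sqrt{2/\theta}$. Applying it again, we find that $f\le\E f+\sigma/\sqrt\theta\le3\sigma/\sqrt\theta$ with probability at least $1-\theta$. It remains to bound $\sigma$ by Theorem \ref{thm:main3} with $K=6$.
\end{proof}

Next we show that one extra color takes care of any set of size polynomially smaller than $1/p$. This is the recoloring argument of Alon and Krivelevich \cite{AK}. We use the Lov\'asz local lemma \cite{AS} in the following form. If each of finitely many events has probability at most $P$ and is mutually independent of all but at most $D$ of the others, and if $eP(D+1)\le1$, then with positive probability none of them occurs.

\begin{lem}\label{lem:recolor}
Let $0<\eps\le1$ and $n^{-11/20}\le p\le n^{-1/3}$. Then whp $G=G(n,p)$ has the following property. If $|R|\le n^{-\eps}/p$, $k\ge np/(6\log n)$ and $\chi(G-R)\le k$, then $\chi(G)\le k+1$.
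\end{lem}
\begin{proof}
Let $t=\lceil2/\eps\rceil$, and write $N(u)$ for the neighborhood of $u$ in $G$. We claim that whp the following two statements hold.
\begin{itemize}
\item[(a)] Every set of $m$ vertices, $1\le m\le n^{-\eps}/p$, spans fewer than $tm$ edges.
\item[(b)] For all vertices $u,u'$, possibly equal, there are at most $16n^2p^3$ ordered pairs $(x,y)$ of adjacent vertices outside $\{u,u'\}$ with $x\in N(u)$ and $y\in N(u')$.
\end{itemize}
The probability that (a) fails is at most
$$\sum_{1\le m\le n^{-\eps}/p}\Big(n\Big(\frac{emp}{2t}\Big)^t\Big)^m\le\sum_{m\ge1}n^{-m}=o(1).$$
For (b), Chernoff's bound shows that whp all degrees are at most $2np$. Fix $u,u'$, reveal the edges at these two vertices, and suppose that both degrees are at most $2np$. The number of relevant edges $xy$ is then binomial, with at most $4n^2p^2$ trials and success probability $p$. It exceeds $8n^2p^3$ with probability at most $\exp(-4n^2p^3/3)$. Each edge gives at most two ordered pairs, and $n^2p^3\ge n^{7/20}$. So (b) follows by a union bound.

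Now fix a graph $G$ satisfying (a) and (b), with $n$ large. Let $R$ and $k$ be as in the statement, and let $\kappa$ be a proper coloring of $G-R$ with colors in $[k]$. Choose disjoint sets $Q_1,\dots,Q_{2t}\subseteq[k]$, each of size at least $k/(4t)$. For every $u\in R$ and $i\in[2t]$, pick a color $c(u,i)\in Q_i$ uniformly and independently, and put
$$X(u,i)=\{x\in N(u)\setminus R:\ \kappa(x)=c(u,i)\}.$$
Each $X(u,i)$ is an independent set. For two distinct indices $(u,i)$ and $(u',i')$, consider the event that some edge of $G$ joins $X(u,i)$ to $X(u',i')$. It occurs only if
$$\big(c(u,i),c(u',i')\big)=\big(\kappa(x),\kappa(y)\big)$$
for one of the pairs $(x,y)$ counted in (b). Its probability is therefore at most
$$P=16n^2p^3\,(4t/k)^2=O(p\log^2n).$$
This event is mutually independent of all the events involving neither of its two indices, so we can take $D=4t|R|$. Since $eP(D+1)=O((n^{-\eps}+p)\log^2n)\le1$, the local lemma provides a choice of the colors $c(u,i)$ for which $X=\bigcup_{u,i}X(u,i)$ is independent.

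Recolor the vertices of $X$ with the new color $k+1$. The coloring of $G-R$ remains proper. Every $u\in R$ now has a list of $2t$ distinct colors $c(u,1),\dots,c(u,2t)$, none of which appears on a neighbor of $u$ outside $R$. By (a), every nonempty subgraph of $G[R]$ has a vertex of degree less than $2t$. Hence $G[R]$ can be colored greedily from these lists, and $\chi(G)\le k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
We may assume that $\eps\le1/12$. The range $p\le n^{-11/20}$ is covered by the theorem of Alon and Krivelevich, see \eqref{eq:AK}. Treating separately the values of $n$ in that range, we may assume that $n^{-11/20}\le p\le n^{-1/3-\eps}$.

Apply Lemma \ref{lem:delete} with $\delta=1/20$, $p_0=1/2$ and $\theta=1/\log n$. By the minimality of $k$, whp $\chi(G)\ge k$. Moreover, whp there is a set $R$ with $\chi(G-R)\le k$ and
$$(p|R|)^2\le C^2\big(np^3+n^{1/20}p\log n\big)\le C^2\big(n^{-3\eps}+n^{-1/4}\big)\le n^{-2\eps}$$
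for large $n$. Lemma \ref{lem:recolor} now shows that whp $\chi(G)\le k+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}
For larger $p$ we color the leftover set with new colors. The following greedy estimate is of the kind used in \cite{Sc,SW}.

\begin{lem}\label{lem:greedy}
Let $0<\eps<1$, $p\le1-\eps$, and let $m=m(n)$ satisfy $mp\ge n^\eps$. There is $C=C(\eps)$ such that whp every set of at most $m$ vertices of $G(n,p)$ induces a graph of chromatic number at most $Cmp/\log n$.
\end{lem}
\begin{proof}
All constants in this proof depend only on $\eps$. Choose $c>0$ with $(1+2c)(1-\eps)<1$, and $\lambda>0$ with $e^\lambda-1\le(1+c)\lambda$. A binomial variable $Y$ satisfies
$$\Pr[Y\ge(1+c)\E Y+x]\le e^{-\lambda x},\qquad x\ge0,$$
by Markov's inequality applied to $e^{\lambda Y}$. We apply this to the number of edges in a set of $u$ vertices, with $x=2u(\log n)/\lambda$, and take a union bound over all nonempty sets. It follows that whp every set of $u\ge1$ vertices induces a graph with a vertex of degree at most
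\begin{equation}\label{eq:mindeg}
(1+c)pu+C_1\log n,\qquad C_1=4/\lambda .
\end{equation}
Assume that this holds. Put $u_0=(C_1\log n+1)/(cp)$ and $u_1=n^{\eps/2}u_0$.

In a set of size $u\ge u_0$, remove a vertex of minimum degree together with its neighbors. At least $(1-(1+2c)p)u\ge e^{-C_2p}u$ vertices remain, for a suitable constant $C_2$. By iterating, we see that every set of size at least $u_1$ contains an independent set of size at least $\eps(\log n)/(2C_2p)$.

Given a set of at most $m$ vertices, remove such independent sets until fewer than $u_1$ vertices remain. This uses at most $2C_2mp/(\eps\log n)$ colors. By \eqref{eq:mindeg}, the remaining vertices can be colored greedily with
$$(1+c)pu_1+C_1\log n+1=O(n^{\eps/2}\log n)$$
colors. This is $O(mp/\log n)$, because $mp\ge n^\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Apply Lemma \ref{lem:delete} with $\delta=1/3$, $p_0=1-\eps$ and $\theta=\max\{1/\omega,1/\log n\}$, which tends to $0$. Since $np^2\ge n^{1/3+2\eps}$, we have $n^{1/3}/p\le np/\log n$ for large $n$. Thus whp $\chi(G)\ge k$, and whp there is a set $R$ with $\chi(G-R)\le k$ and
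$$|R|\le m:=2C\sqrt{\frac{np}{\theta\log n}} .$$
For large $n$ we have $mp\ge\sqrt{np^3/\log n}\ge n^\eps$. By Lemma \ref{lem:greedy}, whp
$$k\le\chi(G)\le k+\chi(G[R])\le k+O\Big(\theta^{-1/2}\sqrt n\,\Big(\frac p{\log n}\Big)^{3/2}\Big).$$
Since $\theta^{-1/2}\le\sqrt\omega=o(\omega)$, the theorem follows.
\end{proof}

\begin{remark}
The window $p=n^{-1/3+o(1)}$ lies between Theorems \ref{thm:main1} and \ref{thm:main2}. There one can color $G[R]$ by \eqref{eq:mindeg} alone, which gives an interval of length $n^{o(1)}$. Hence, for all $p\le1-\eps$, the chromatic number lies whp in an interval of length $n^{o(1)}(1+\sqrt n\,p^{3/2})$.
\end{remark}

\section{Summary and Discussions}
\subsection{The range of two-point concentration}
Theorem \ref{thm:main1} shows that $n^{-1/2}$ is not the limit of two-point concentration. It does not determine the true limit, and we do not claim that $n^{-1/3}$ is optimal. The exponent $1/3$ arises because our leftover set has size about $\sqrt{np}$, while one color class holds about $1/p$ vertices, up to logarithmic factors. The dominant term in Theorem \ref{thm:main3} comes from the characters with at least $c(\log n)/p$ vertices, for which we use only Lemma \ref{lem:basic} (i). Further progress by this method would require a better estimate for those characters.

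\subsection{Constant edge probability}
Suppose that the worst-case width of $\chi(G(n,1/2))$ is $\sqrt n/(\log n)^{b+o(1)}$. The earlier results give $1\le b\le3$, and Theorem \ref{thm:main2} narrows this to $3/2\le b\le3$. The conjectures of Heckel and Riordan \cite{HR} predict $b=3$, and this remains open.

\begin{thebibliography}{99}

\bibitem{AK} N. Alon and M. Krivelevich, \emph{The concentration of the chromatic number of random graphs}, Combinatorica \textbf{17} (1997), 303--313.

\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem{BGX} D. P. Blecher, L. Gao and B. Xu, \emph{Geometric influences on quantum Boolean cubes}, arXiv preprint, 2024.

\bibitem{Bol} B. Bollob\'as, \emph{The chromatic number of random graphs}, Combinatorica \textbf{8} (1988), 49--55.

\bibitem{BK} J. Bourgain and G. Kalai, \emph{Influences of variables and threshold intervals under group symmetries}, Geom. Funct. Anal. \textbf{7} (1997), 438--461.

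\bibitem{F} E. Friedgut, \emph{Sharp thresholds of graph properties, and the $k$-SAT problem} (with an appendix by J. Bourgain), J. Amer. Math. Soc. \textbf{12} (1999), 1017--1054.

\bibitem{H} A. Heckel, \emph{Non-concentration of the chromatic number of a random graph}, J. Amer. Math. Soc. \textbf{34} (2021), 245--260.

\bibitem{HP} A. Heckel and K. Panagiotou, \emph{Colouring random graphs: tame colourings}, arXiv:2306.07253.

\bibitem{HR} A. Heckel and O. Riordan, \emph{How does the chromatic number of a random graph vary?}, J. Lond. Math. Soc. \textbf{108} (2023), 1769--1815.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, \emph{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. \textbf{37} (2024), 245--279.

\bibitem{KKKMS} E. Kelman, S. Khot, G. Kindler, D. Minzer and M. Safra, \emph{Theorems of KKL, Friedgut, and Talagrand via random restrictions and log-Sobolev inequality}, Proceedings of ITCS 2021.

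\bibitem{L1} T. {\L}uczak, \emph{The chromatic number of random graphs}, Combinatorica \textbf{11} (1991), 45--54.

\bibitem{L2} T. {\L}uczak, \emph{A note on the sharp concentration of the chromatic number of random graphs}, Combinatorica \textbf{11} (1991), 295--297.

\bibitem{M} Y. Mansour, \emph{An $O(n^{\log\log n})$ learning algorithm for DNF under the uniform distribution}, J. Comput. System Sci. \textbf{50} (1995), 543--550.

\bibitem{O} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem{Sc} A. Scott, \emph{On the concentration of the chromatic number of random graphs}, arXiv:0806.0178.

\bibitem{SS} E. Shamir and J. Spencer, \emph{Sharp concentration of the chromatic number on random graphs $G_{n,p}$}, Combinatorica \textbf{7} (1987), 121--129.

\bibitem{SW} E. Surya and L. Warnke, \emph{On the concentration of the chromatic number of random graphs}, Electron. J. Combin. \textbf{31} (2024).

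\end{thebibliography}

\end{document}
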